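\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\M}{\mathcal M}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp bounds for spectral shift]{Sharp bounds for higher order spectral shift functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a perturbation $V$ in the Schatten $p$-class of a semi-finite von Neumann algebra, we express the spectral shift functions of all orders from $p\ge3$ on as integrals of splines against one positive measure on the plane. This proves Koplienko's conjecture with the optimal constant $1/p!$ for every semi-finite trace. It also gives optimal rearrangement, $L^q$ and smoothness estimates. We determine exactly which functions are spectral shift functions of a given order $p\geq2$, and we obtain an exact weighted identity for form perturbations of semibounded operators.
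\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\M$ is a von Neumann algebra on a Hilbert space $\Hc$ with a normal faithful semi-finite trace $\tau$. The operator $H_0=H_0^*$ is affiliated with $\M$, and $V=V^*\in\M$. We are interested in the trace of the Taylor remainder
\begin{equation}\label{rem}
R_{p,H_0,V}(f)=f(H_0+V)-\sum_{j=0}^{p-1}\frac1{j!}\frac{d^j}{ds^j}\Big|_{s=0}f(H_0+sV).
\end{equation}
Let $\W_p$ consist of the functions $f(\la)=\int e^{ix\la}\,d\mu_f(x)$ with $\int(1+|x|)^p\,d|\mu_f|<\infty$. If $\tau(|V|^p)<\infty$, the \emph{spectral shift function of order $p$} is the unique $\eta_p\in L^1(\R)$ such that
\begin{equation}\label{tr}
\tau[R_{p,H_0,V}(f)]=\int_\R f^{(p)}(t)\,\eta_p(t)\,dt
\end{equation}
for all $f\in\W_p$. When $H_0$ and $V$ commute, Taylor's formula produces $\eta_p$ together with the bound
\begin{equation}\label{kop}
\norm{\eta_p}_1\le\frac{\tau(|V|^p)}{p!}.
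\end{equation}

For noncommuting operators, \eqref{tr} and \eqref{kop} go back to Krein \cite{Krein} for $p=1$ and to Koplienko \cite{Kop} for $p=2$. Koplienko's conjecture, in the form recorded in \cite{DS}, asks for a representing measure obeying the bound \eqref{kop} for every $p$. Dykema and Skripka \cite[Section 5]{DS} treated Hilbert--Schmidt perturbations in $\mathcal B(\Hc)$. They constructed a measure of variation at most $\tau(V^2)^{p/2}/p!$ and found its density for bounded $H_0$. For a general trace they reached $p=3$, and for a finite trace they reached all $p$ under a freeness assumption.

Potapov, Skripka and Sukochev \cite{PSS} then proved that $\eta_p$ exists whenever $\tau(|V|^p)<\infty$, with $\norm{\eta_p}_1\le c_p\,\tau(|V|^p)$; see also \cite{CCGP} for the semi-finite setting. The constant $c_p$ comes from estimates for multiple operator integrals, and the proof gives no formula for $\eta_p$. More recently, Pradhan and Skripka \cite{PS1} showed that in $\mathcal B(\Hc)$ one has $\eta_p\ge0$ if $p$ is even or $V\geq0$, which yields \eqref{kop} in those cases. They argue by reduction to Hein\"avaara's theorem on matrices \cite{Hei}, and such a reduction is not available for a general trace.

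We prove that for $p\ge3$, with no further assumption on $\M$, $H_0$ or $V$,
\begin{equation}\label{intro}
\eta_p(t)=\int\kappa_{p-2}(t;a,b)\,d\Omega(a,b).
\end{equation}
Here $\kappa_{q}(\cdot\,;a,b)$ is the spectral shift function of order $q$ of the two numbers $a,b$. The measure $\Omega$ is positive and independent of $p$, and its second marginal \emph{does not depend on $H_0$}. This gives \eqref{kop} in full generality (Theorem \ref{main}), and it has three further consequences.

First, \eqref{kop} is the case $A=\R$ of the optimal inequality
\[
\int_A|\eta_p(t)|\,dt\le\frac1{p!}\,\tau\big[|V|^p-(|V|-|A|)_+^p\big],
\]
where $|A|$ is the Lebesgue measure of $A$ (Theorem \ref{est}). Thus the pair $(0,|V|)$ maximizes every $L^q$-norm of $\eta_p$. For Krein's function this extremal property is due to Hundertmark and Simon \cite{HS}.

Second, we identify the set of all spectral shift functions of order $p$ (Theorem \ref{range}). For even $p$ it consists of the nonnegative, integrable, lower semicontinuous functions. The closest earlier result, by Gesztesy, Pushnitski and Simon \cite{GPS}, says that all nonnegative Riemann integrable functions of compact support occur when $p=2$.

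Third, we treat form perturbations of a semibounded $H_0$ (Theorem \ref{form}). For relative Schatten perturbations, van Nuland and Skripka \cite{vNS} obtained $\eta_p$ integrable with the weight $(1+|t|)^{-p-\varepsilon}$, and its sign for semibounded $H_0$ is studied in \cite{PS2}. In the semibounded case we remove $\varepsilon$ and compute the weighted integrals exactly.

The positivity behind \eqref{intro} is not new for bounded operators and a finite trace. It originates in \cite{Hei}. Up to the contribution of a commuting pair, $\Omega$ is then the measure constructed by Dinh, Le and Vuong \cite{DLV} for matrices, and by Dinh, Ho and Le \cite{DHL} for finite algebras on the basis of work of P\u aunescu, R\u adulescu and Thom \cite{PRT}. Those papers are concerned with the Bessis--Moussa--Villani conjecture. What we add is the construction of $\Omega$ for an infinite trace, unbounded $H_0$ and $V$ outside the Hilbert--Schmidt class, the formula \eqref{intro}, and the consequences just listed. The estimates of \cite{PSS} are not used.

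Sections \ref{s:scalar}--\ref{s:finite} contain the tools. The results are stated in Section \ref{s:main} and proved in Sections \ref{s:semi}--\ref{s:form}. We write $\norm{X}_p=\tau(|X|^p)^{1/p}$ and $\Lc_p=\{X\in\M:\norm X_p<\infty\}$. For self-adjoint $X$, we denote its spectral measure by $E_X$, its positive and negative parts by $X_\pm$, and the convex hull of its spectrum by $\Lambda_X$. Finally, $x_+^0=\chi_{(0,\infty)}(x)$ and $(J\phi)(x)=\int_0^x\phi(u)\,du$.

\section{Scalar remainders and splines}\label{s:scalar}

For $q\ge1$ and $g\in C^q(\R)$, Taylor's formula reads
\begin{equation}\label{taylor}
r_q(g;a,b):=g(a+b)-\sum_{j=0}^{q-1}\frac{b^j}{j!}g^{(j)}(a)=\int_\R g^{(q)}(t)\,\kappa_q(t;a,b)\,dt,
\end{equation}
where
\[
\kappa_q(t;a,b)=\begin{cases}(\sgn b)^q\,\dfrac{|a+b-t|^{q-1}}{(q-1)!}&\text{if $t$ is strictly between $a$ and $a+b$},\\[1ex]0&\text{otherwise.}\end{cases}
\]

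\begin{lemma}\label{spline}
Let $\kappa=\kappa_q(\cdot\,;a,b)$ and $k(u)=(|b|-u)_+^{q-1}/(q-1)!$ for $u>0$.
\begin{enumerate}
\item[(i)] The function $|\kappa|$ is lower semicontinuous, and $\int_A|\kappa|\le\int_0^{|A|}k$ for Borel sets $A$, with equality for $A=\R$.
\item[(ii)] $\norm{\kappa(\cdot+h)-\kappa}_1=2\int_0^{|h|}k$ for $h\in\R$.
\item[(iii)] If $\omega$ is nondecreasing and $|g^{(q-1)}(s)-g^{(q-1)}(t)|\le\omega(|s-t|)$ for all $s,t$, then $|r_q(g;a,b)|\le(J^{q-1}\omega)(|b|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $|\kappa|$ is continuous on an open interval and zero elsewhere. Up to a sign, a translation and a reflection, $\kappa$ is the nonincreasing function $k$ extended by zero to $(-\infty,0]$. This gives (i) and (ii). For (iii), note that $r_q(g;a,\cdot)$ is obtained by applying $J^{q-1}$ to $b\mapsto g^{(q-1)}(a+b)-g^{(q-1)}(a)$.
\end{proof}

For $V=V^*\in\Lc_p$ we put
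\[
w_V(b)=\tau[(V-b)_+]\quad(b>0),\qquad w_V(b)=\tau[(b-V)_+]\quad(b<0).
\]
This function is finite and vanishes for $|b|\ge\norm V$. Since $(J^2\phi)(v)=\int_0^\infty\phi(b)(v-b)_+\,db$ for $v\geq0$, Tonelli's theorem gives
\begin{equation}\label{weight}
\int_0^\infty\phi(b)\,w_V(\pm b)\,db=\tau\big[(J^2\phi)(V_\pm)\big]
\end{equation}
for Borel $\phi\ge0$. In particular, $\int|b|^{k-2}w_V(b)\,db=\norm V_k^k/(k(k-1))$ for $k\ge2$.

\section{Traces of operator remainders}\label{s:rem}

Let $\Sigma_k=\{s\in[0,1]^{k+1}:s_0+\dots+s_k=1\}$, with Lebesgue measure of total mass $1/k!$. For $V=V^*\in\Lc_p$ and $k\ge p\ge2$, set
\[
d_k(x)=d_k(x;H_0,V)=\int_{\Sigma_k}\tau\big[e^{is_0xH_0}Ve^{is_1xH_0}\cdots Ve^{is_kxH_0}\big]\,ds.
\]
By H\"older's inequality, $|d_k(x)|\le\norm V_p^p\norm V^{k-p}/k!$ for real $x$.

Write $e_x(\la)=e^{ix\la}$. We use the following standard facts (see \cite{ACDS} and \cite[Section 3]{DS}). If $f\in\W_p$, then $R_{p,H_0,V}(f)\in\Lc_1$ and
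\begin{equation}\label{fourier}
\tau[R_{p,H_0,V}(f)]=\int_\R\tau[R_{p,H_0,V}(e_x)]\,d\mu_f(x).
\end{equation}
Iteration of Duhamel's formula gives the absolutely convergent series
\begin{equation}\label{dyson}
\tau[R_{p,H_0,sV}(e_x)]=\sum_{k\ge p}(ixs)^kd_k(x),\qquad s,x\in\R.
\end{equation}

\begin{lemma}\label{cont}
Let $k\ge2$ and $V=V^*\in\Lc_k$.
\begin{enumerate}
\item[(i)] If a bounded sequence $X_n\in\M$ tends to $0$ strongly, then $\norm{X_nV}_k\to0$.
\item[(ii)] The function $d_k$ is continuous on $\R$. If $e^{ixH_n}\to e^{ixH_0}$ strongly for all real $x$ and $\norm{V_n-V}_k\to0$, then $d_k(\cdot\,;H_n,V_n)\to d_k(\cdot\,;H_0,V)$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), approximation in $\norm\cdot_k$ lets us assume $V\in\Lc_2$. Then
\[
\norm{X_nV}_k^k\le\norm{X_nV}^{k-2}\,\tau[VX_n^*X_nV]\to0
\]
by normality of $\tau$. For (ii), cyclicity turns the integrand of $d_k$ into the trace of a product of $k$ factors of the form $e^{iyH_0}V$. Now apply (i), H\"older's inequality and dominated convergence.
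\end{proof}

\section{A planar measure for a finite trace}\label{s:finite}

In this section $\tau(I)<\infty$ and $H=H^*\in\M$, with $\Lambda_H=[\alpha,\beta]$. The lemma below is \cite[Proposition 3.2 and Lemma 4.1]{PRT}; the matrix case is in \cite{DLV}. The proposition after it is a variant of \cite[Theorem 8]{DHL}. For completeness we give proofs, using the ideas of these papers.

\begin{lemma}\label{herglotz}
Let $B=B^*\in\M$ be invertible. There is a positive measure $\rho_B$ on $\Lambda_H$, of mass $\tau(B_+)$, such that for all real $z<\alpha$,
\begin{equation}\label{cauchy}
\int\frac{d\rho_B(a)}{a-z}=\tau[(K_z)_+]=\int_0^\infty\tau\big[E_{B-x(H-z)}((0,\infty))\big]\,dx,
\end{equation}
where $K_z=(H-z)^{-1/2}B(H-z)^{-1/2}$.
\end{lemma}

\begin{proof}
For $z\in\C\setminus\Lambda_H$, consider the invertible operator $T(z)=B(H-z)^{-1}$ and the sector
\[
C_z=\{c/(a-z):c>0,\ a\in\Lambda_H\}.
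\]
If $\la\in\sigma(T(z))$, then $B-\la(H-z)$ is not invertible, so some state $\varphi$ satisfies $\varphi(B)=\la(\varphi(H)-z)$. Hence $\sigma(T(z))\subset C_z\cup(-C_z)$. Locally in $z$, the sectors $C_z$ lie in a fixed open half-plane bounded by a line through $0$. Therefore the Riesz idempotent $\Pi(z)$ of $T(z)$ for $\sigma(T(z))\cap C_z$ is analytic on $\C\setminus\Lambda_H$, and so is $G(z)=\tau[T(z)\Pi(z)]$.

Let $Q$ be the orthogonal projection onto the range of $\Pi(z)$, and let $X=QT(z)Q$. Then $G(z)=\tau(X)$, so $G(z)=O(1/|z|)$ at infinity. If $\im z>0$ and $Q\ne0$, the spectrum of $X$ in $Q\M Q$ lies in $C_z$, hence in the upper half-plane. The element
\[
Y=\int_0^\infty(e^{isX})^*e^{isX}\,ds
\]
of $Q\M Q$ is then positive and invertible, and $i(YX-X^*Y)=-Q$. Multiplying by $Y^{-1}$ and taking the trace gives $2\im G(z)=\tau(Y^{-1})\ge0$.

For real $z<\alpha$, the operator $T(z)$ is similar to $K_z$ and $C_z=(0,\infty)$, so $G(z)=\tau[(K_z)_+]$. In the same way $G$ is real on $(\beta,\infty)$. By the Herglotz representation theorem, $G(z)=\int(a-z)^{-1}d\rho_B(a)$ with $\rho_B\ge0$ supported in $\Lambda_H$. Its mass is $\lim_{z\to-\infty}|z|G(z)=\tau(B_+)$.

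Finally, $\tau[(K_z)_+]=\int_0^\infty\tau[E_{K_z-x}((0,\infty))]\,dx$. It remains to check that
\[
\tau[E_{C^*ZC}((0,\infty))]=\tau[E_Z((0,\infty))]
\]
for $Z=Z^*\in\M$ and invertible $C\in\M$. The projection onto $CE_{C^*ZC}((0,\infty))\Hc$ is equivalent to $E_{C^*ZC}((0,\infty))$ and has zero intersection with $E_Z((-\infty,0])$. This gives one inequality, and the other follows by symmetry.
\end{proof}

\begin{prop}\label{finite}
Let $V=V^*\in\M$ have finite spectrum. There is a positive measure $\Omega$ on $\Lambda_H\times(\R\setminus\{0\})$ with second marginal $w_V(b)\,db$ such that
\[
\int b^{k-2}e^{ixa}\,d\Omega(a,b)=(k-2)!\,d_k(x;H,V),\qquad k\ge2,\ x\in\R.
\]
\end{prop}

\begin{proof}
The functions $a\mapsto(a-z)^{-1}$, $z<\alpha$, span a dense subspace of $C(\Lambda_H)$. So \eqref{cauchy} shows that $\rho_{V-b}$ and $\rho_{b-V}$ are weakly continuous in $b\notin\sigma(V)$, and that
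\begin{equation}\label{diff}
\rho_{V-b}-\rho_{b-V}=\tau[E_H(\cdot)(V-b)].
\end{equation}
Define $\Omega$ as $\rho_{V-b}(da)\,db$ for $b>0$ and as $\rho_{b-V}(da)\,db$ for $b<0$. It has the required marginal, hence bounded support.

For $y>0$ and $z<\alpha$, formula \eqref{cauchy} and Tonelli's theorem give
\begin{align*}
\int_\R e^{yb}\int\frac{d\rho_{V-b}(a)}{a-z}\,db
&=\int_0^\infty\!\!\int_\R e^{yb}\,\tau\big[E_{V-x(H-z)}((b,\infty))\big]\,db\,dx\\
&=\frac1{y^2}\int_0^\infty e^{xz}\,\tau\big[e^{yV-xH}\big]\,dx.
\end{align*}
Since $(a-z)^{-1}=\int_0^\infty e^{xz}e^{-xa}\,dx$, uniqueness of Laplace transforms yields
\[
\tau\big[e^{yV-xH}\big]=y^2\int_\R\int e^{yb-xa}\,d\rho_{V-b}(a)\,db,\qquad x,y>0.
\]
Apply \eqref{diff} for $b<0$, together with $y^2\int_{-\infty}^0e^{yb}(V-b)\,db=I+yV$. We get
\[
\tau\big[e^{yV-xH}-e^{-xH}(I+yV)\big]=y^2\int e^{yb-xa}\,d\Omega(a,b).
\]
Both sides are entire in $(x,y)$. Replace $x$ by $-ix$ and compare the coefficients of $y^k$.
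\end{proof}

\section{Main results}\label{s:main}

From now on $\tau$ is an arbitrary normal faithful semi-finite trace.

\begin{thm}\label{main}
Let $p\ge3$, let $H_0=H_0^*$ be affiliated with $\M$, and let $V=V^*\in\Lc_p$.

{\rm(i)} There is a unique positive Borel measure $\Omega=\Omega_{H_0,V}$ on $\R\times(\R\setminus\{0\})$ with second marginal $w_V(b)\,db$ such that
\begin{equation}\label{moments}
\int b^{k-2}e^{ixa}\,d\Omega(a,b)=(k-2)!\,d_k(x),\qquad k\ge p,\ x\in\R.
\end{equation}
It is carried by $\Lambda_{H_0}\times\R$ and does not depend on $p$.

{\rm(ii)} The functions
\begin{equation}\label{etapm}
\eta_p^\pm(t)=\int_{\{\pm b>0\}}|\kappa_{p-2}(t;a,b)|\,d\Omega(a,b)
\end{equation}
are nonnegative and lower semicontinuous, and $\int_\R\eta_p^\pm=\tau(V_\pm^p)/p!$. The spectral shift function of order $p$ is
\[
\eta_p=\eta_p^++(-1)^p\eta_p^-.
\]
In particular, \eqref{kop} holds. If $p$ is even or $V\ge0$, then $\eta_p\ge0$ and \eqref{kop} is an equality.

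{\rm(iii)} If $H_0\ge\alpha I$, then for all real $z<\alpha$ and Borel sets $A\subset(0,\infty)$,
\[
\int_{\R\times A}\frac{d\Omega(a,b)}{a-z}=\int_A\int_0^\infty\tau\big[E_{V-x(H_0-z)}((b,\infty))\big]\,dx\,db.
\]
\end{thm}

By uniqueness, $\Omega_{H_0,-V}$ is the image of $\Omega_{H_0,V}$ under $b\mapsto-b$. For semibounded $H_0$, part (iii) therefore determines $\Omega$, and with it every $\eta_p$, from spectral counting functions.

The next theorem compares $\eta_p$ with the spectral shift function of the pair $(0,|V|)$. That function vanishes on $(-\infty,0)$ and equals
\[
\theta_p(u)=\frac{\tau\big[(|V|-u)_+^{p-1}\big]}{(p-1)!},\qquad u>0.
\]

\begin{thm}\label{est}
Under the hypotheses of Theorem \ref{main}, the following hold.

{\rm(i)} For every Borel set $A\subset\R$,
\[
\int_A|\eta_p|\le\int_0^{|A|}\theta_p=\frac1{p!}\,\tau\big[|V|^p-(|V|-|A|)_+^p\big].
\]
Hence $\int_\R F(|\eta_p|)\le\int_0^\infty F(\theta_p)$ for every convex $F:[0,\infty)\to[0,\infty)$ with $F(0)=0$. Moreover,
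\begin{equation}\label{Lq}
\norm{\eta_p}_q\le\frac{\tau\big(|V|^{p-1+1/q}\big)}{(p-1)!\,\big((p-1)q+1\big)^{1/q}}\quad(1\le q<\infty),\qquad
\norm{\eta_p}_\infty\le\frac{\tau(|V|^{p-1})}{(p-1)!}.
\end{equation}

{\rm(ii)} For every $h\in\R$, we have $\norm{\eta_p(\cdot+h)-\eta_p}_1\le2\int_0^{|h|}\theta_p$.

{\rm(iii)} Let $f\in\W_p$, and let $\omega$ be a nondecreasing function with $|f^{(p-1)}(s)-f^{(p-1)}(t)|\le\omega(|s-t|)$ for all $s,t$. Then
\[
\big|\tau[R_{p,H_0,V}(f)]\big|\le\tau\big[(J^{p-1}\omega)(|V|)\big].
\]
\end{thm}

\begin{remark}
For $H_0=0$ and $V\ge0$, equality holds in (ii), and in the first inequality of (i) with $A=(0,|A|)$. If $V$ is also a multiple of a projection, equality holds in \eqref{Lq}. So none of these bounds can be lowered. Part (iii) says that the scalar estimate of Lemma \ref{spline}(iii) holds for traces with no additional constant. For example, if $f^{(p-1)}$ is H\"older continuous with exponent $\gamma\in(0,1]$ and constant $L$, then
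\[
\big|\tau[R_{p,H_0,V}(f)]\big|\le\frac{L\,\tau(|V|^{p-1+\gamma})}{(1+\gamma)(2+\gamma)\cdots(p-1+\gamma)}.
\]
\end{remark}

\begin{thm}\label{range}
Let $p\ge2$, and let $\eta\in L^1(\R)$ be real-valued.

{\rm(i)} Let $p$ be even. Then $\eta$ is the spectral shift function of order $p$ of some pair $(H_0,V)$, in some $(\M,\tau)$, if and only if it agrees a.e.\ with a lower semicontinuous function $\R\to[0,\infty]$. For odd $p$, the same condition characterizes the spectral shift functions of pairs with $V\ge0$.

{\rm(ii)} If $p$ is odd and the sign of $V$ is unrestricted, every $\eta$ occurs.

In all cases the pair can be chosen to consist of diagonal operators on $\ell^2$.
\end{thm}

For instance, the indicator of a nowhere dense compact set of positive measure is not a spectral shift function of any even order, Koplienko's order $p=2$ included.

In the last theorem, $\mathfrak R_b$ denotes the set of rational functions that are bounded on $\R$, and
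\[
\ell_p^\pm(x)=\int_0^x\frac{u^{p-1}}{1\pm u}\,du.
\]

\begin{thm}\label{form}
Let $p\ge3$, and let $H_0\ge cI$ be affiliated with $\M$, where $c>0$. Let $K=K^*\in\Lc_p$ satisfy $I+K\ge\delta I$, where $0<\delta\le1$. Put
\[
H_s=H_0^{1/2}(I+sK)H_0^{1/2},\qquad0\le s\le1,
\]
and define $R_p(f)$ by \eqref{rem} with $H_s$ in place of $H_0+sV$. Then there are lower semicontinuous functions $\eta_p^\pm\ge0$, supported in $[c\delta,\infty)$, such that
\begin{equation}\label{wid}
\int_0^\infty\frac{\eta_p^\pm(t)}{t^p}\,dt=\frac{\tau[\ell_p^\pm(K_\pm)]}{(p-1)!}\le\frac{\tau(K_\pm^p)}{\delta\,p!},
\end{equation}
and $\eta_p=\eta_p^++(-1)^p\eta_p^-$ satisfies $\tau[R_p(f)]=\int f^{(p)}\eta_p$ for all $f\in\mathfrak R_b$.
\end{thm}

\begin{remark}
Suppose that $H_0$ is bounded below, $V=V^*\in\M$ and $V(H_0-i)^{-1}\in\Lc_p$. After adding a constant to $H_0$, the operator $K=H_0^{-1/2}VH_0^{-1/2}$ satisfies $\norm K<1$. Also $\norm K_p\le\norm{VH_0^{-1}}_p$ by the three lines theorem, and $H_s=H_0+sV$. Thus Theorem \ref{form} covers relative Schatten perturbations of semibounded operators. It also allows perturbations that exist only as quadratic forms.
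\end{remark}

\section{Spectral shift functions for a semi-finite trace}\label{s:semi}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
\emph{Step 1: reduction to finite corners.}
Choose Borel functions $h_n:\sigma(H_0)\to\sigma(H_0)$, each with finitely many values, such that $h_n(\la)\to\la$ pointwise. Let $v_n(\la)=2^{-n}\lfloor2^n|\la|\rfloor\sgn\la$, and put $H_n=h_n(H_0)$ and $V_n=v_n(V)$. Then $e^{ixH_n}\to e^{ixH_0}$ strongly, $\norm{V_n-V}_k\to0$ for $k\ge p$, and $w_{V_n}\uparrow w_V$. The operator $V_n$ has finite spectrum, and its support projection $Q$ has finite trace.

Let $P_1,\dots,P_N$ be the eigenprojections of $H_n$, and let $P$ be the sum of the range projections of $P_1Q,\dots,P_NQ$. The $j$th summand lies under $P_j$ and has trace at most $\tau(Q)$. So $P$ is a projection of finite trace commuting with $H_n$. Moreover $PQ=\sum_jP_jQ=Q$.

Consequently $w_{V_n}$ and $d_k(\cdot\,;H_n,V_n)$ can be computed in $P\M P$. Proposition \ref{finite} provides a measure $\Omega_n\ge0$ on $\Lambda_{H_0}\times(\R\setminus\{0\})$ that has second marginal $w_{V_n}(b)\,db$ and satisfies \eqref{moments} for the pair $(H_n,V_n)$.

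\emph{Step 2: convergence.}
Fix an even $m\ge p$. The measures $\nu_n=b^{m-2}\Omega_n$ are finite, positive and carried by $\Lambda_{H_0}\times[-\norm V,\norm V]$. Their Fourier transforms are
\begin{equation}\label{ft}
\int e^{i(xa+yb)}\,d\nu_n=\sum_{j\ge0}\frac{(iy)^j}{j!}\,(m+j-2)!\,d_{m+j}(x;H_n,V_n).
\end{equation}
The $j$th term is bounded by $\norm V_m^m(|y|\norm V)^j/j!$. By Lemma \ref{cont}, the right-hand side converges pointwise to a continuous function. By L\'evy's continuity theorem, $\nu_n$ converges weakly to a finite measure $\nu\ge0$ carried by the same closed set.

The second marginal of $\nu$ is $b^{m-2}w_V(b)\,db$, so $\nu$ does not charge the line $b=0$. Put $\Omega=b^{2-m}\nu$. This measure has second marginal $w_V(b)\,db$.

\emph{Step 3: moments and uniqueness.}
Let $k\ge p$. Let $\chi:\R\to[0,1]$ be continuous, zero near $0$, and equal to $1$ for $|b|\ge\varepsilon$. Weak convergence gives
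\[
\int\chi(b)b^{k-2}e^{ixa}\,d\Omega_n\to\int\chi(b)b^{k-2}e^{ixa}\,d\Omega.
\]
Removing $\chi$ changes each of these integrals by at most $\int_{|b|<\varepsilon}|b|^{k-2}w_V(b)\,db$. By \eqref{weight}, this tends to $0$ with $\varepsilon$. Together with Lemma \ref{cont}, this proves \eqref{moments}.

For any measure with the stated marginal, the identities \eqref{moments} with $k\ge m$ determine the Fourier transform of $b^{m-2}\Omega$, as in \eqref{ft}. Since $m$ may be arbitrarily large, $\Omega$ is unique and independent of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
Substituting \eqref{moments} in \eqref{dyson} gives
\[
\tau[R_{p,H_0,sV}(e_x)]=s^2\int(ix)^2e^{ixa}\sum_{j\ge p-2}\frac{(ixsb)^j}{j!}\,d\Omega
=s^2\int r_{p-2}(e_x'';a,sb)\,d\Omega.
\]
We have $|r_{p-2}(e_x'';a,sb)|\le|x|^p|sb|^{p-2}$ and $\int|b|^{p-2}d\Omega<\infty$. So \eqref{fourier} and Fubini's theorem yield
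\begin{equation}\label{master}
\tau[R_{p,H_0,sV}(f)]=s^2\int r_{p-2}(f'';a,sb)\,d\Omega(a,b),\qquad f\in\W_p,\ s\in\R.
\end{equation}
By Lemma \ref{spline}(i) and \eqref{weight},
\[
\int_\R\eta_p^\pm=\int_0^\infty\frac{b^{p-2}}{(p-2)!}\,w_V(\pm b)\,db=\frac{\tau(V_\pm^p)}{p!}.
\]
We may therefore insert \eqref{taylor} in \eqref{master} with $s=1$ and change the order of integration. This gives \eqref{tr} with $\eta_p=\eta_p^++(-1)^p\eta_p^-$. Lower semicontinuity of $\eta_p^\pm$ follows from Lemma \ref{spline}(i) and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
Take $0\le\phi\in C_c^\infty((0,\infty))$, extended by zero, and let $\psi=J\phi$. For $x>0$ choose $f\in C_c^\infty(\R)$ with
\[
f(\la)=\psi(-x(\la-z))\quad\text{for }\la\ge\alpha-\norm V/x,
\]
vanishing on $[z,\infty)$. Then $f(H_0+sV)=0$ for small $s$, so $R_{p,H_0,-V/x}(f)=\psi(V-x(H_0-z))$. Also, all derivatives of $f$ vanish at points $a\ge\alpha$. Hence \eqref{master} with $s=-1/x$ reads
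\[
\int_0^\infty\phi(b)\,\tau\big[E_{V-x(H_0-z)}((b,\infty))\big]\,db=\int\phi'(b-x(a-z))\,d\Omega(a,b).
\]
Integrate over $x>0$. The right-hand side converges absolutely, because $\Omega$ is finite on $\{b\ge\min\operatorname{supp}\phi\}$ and $a-z\ge\alpha-z>0$. It equals $\int\phi(b)(a-z)^{-1}d\Omega$. As $\phi$ is arbitrary, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
For $u>0$, apply \eqref{weight} with both signs to $\phi(b)=(b-u)_+^{p-3}/(p-3)!$ and add the results:
\begin{equation}\label{theta}
\int\frac{(|b|-u)_+^{p-3}}{(p-3)!}\,d\Omega(a,b)=\theta_p(u).
\end{equation}
Now integrate the bounds in Lemma \ref{spline}(i),(ii), with $q=p-2$, against $\Omega$. By \eqref{intro} and \eqref{theta}, this gives the first inequality of (i), and (ii).

Since $\theta_p$ is nonincreasing, that inequality says that $|\eta_p|$ is submajorized by $\theta_p$. The inequality for $F$ follows from the Hardy--Littlewood--P\'olya theorem, and $\norm{\eta_p}_q\le\norm{\theta_p}_q$ for $1\le q\le\infty$. Minkowski's integral inequality gives
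\[
(p-1)!\,\norm{\theta_p}_q\le\int_{(0,\infty)}\big\Vert(v-\cdot)_+^{p-1}\big\Vert_{L^q(0,\infty)}\,\tau[E_{|V|}(dv)],
\]
and evaluating the norm under the integral yields \eqref{Lq}.

Finally, \eqref{master}, Lemma \ref{spline}(iii) and \eqref{weight} give
\[
\big|\tau[R_{p,H_0,V}(f)]\big|\le\int(J^{p-3}\omega)(|b|)\,w_V(b)\,db=\tau\big[(J^{p-1}\omega)(|V|)\big].\qedhere
\]
\end{proof}

\section{The set of spectral shift functions}\label{s:range}

For $p\ge3$, necessity in Theorem \ref{range}(i) is contained in Theorem \ref{main}(ii). For $p=2$ we integrate a spline against a two-variable spectral measure, in the manner of \cite[Sections 4 and 9]{DS}. The treatment of the diagonal may be compared with \cite[Proposition 7]{DHL}.

\begin{lemma}\label{two}
If $V=V^*\in\Lc_2$, then $\eta_2$ has a nonnegative lower semicontinuous representative.
\end{lemma}

\begin{proof}
Let $H_1=H_0+V$. Left multiplication by $E_{H_0}$ and right multiplication by $E_{H_1}$ are commuting spectral measures on $L_2(\M,\tau)$. Let $\mathcal E$ be their joint spectral measure, and let $m=\langle\mathcal E(\cdot)V,V\rangle$. This is a finite positive measure on $\R^2$. Two applications of Duhamel's formula give
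\[
R_{2,H_0,V}(e_x)=(ix)^2\int_{\Sigma_2}e^{is_0xH_0}Ve^{is_1xH_1}Ve^{is_2xH_0}\,ds.
\]
Taking traces and using \eqref{fourier}, we obtain for $f\in\W_2$
\begin{equation}\label{p2}
\tau[R_{2,H_0,V}(f)]=\int\int_0^1(1-s)f''(\la+s(\mu-\la))\,ds\,dm(\la,\mu).
\end{equation}

We claim that $m$ vanishes on the diagonal $D$. Let $X_n=\sum_\Delta E_{H_0}(\Delta)VE_{H_1}(\Delta)$, where $\Delta$ runs over the half-open dyadic intervals of length $2^{-n}$. Then $X_n\to\mathcal E(D)V$ in $L_2$. Writing $V=(H_1-c)-(H_0-c)$, with $c$ the midpoint of $\Delta$, shows that each summand has operator norm at most $2^{-n}$. The summands have orthogonal left supports and orthogonal right supports, so $\norm{X_n}\le2^{-n}$. Pairing with elements of $\Lc_1$ gives $\mathcal E(D)V=0$, as claimed.

Thus \eqref{p2} and \eqref{taylor} yield
\[
\eta_2(t)=\int_{\R^2\setminus D}\frac{\kappa_2(t;\la,\mu-\la)}{(\mu-\la)^2}\,dm(\la,\mu),
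\]
and Fatou's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
It remains to construct the pairs. Suppose that $\sum_j|b_j|^p<\infty$. The diagonal operators $H_0=\operatorname{diag}(a_j)$ and $V=\operatorname{diag}(b_j)$ then have $\eta_p=\sum_j\kappa_p(\cdot\,;a_j,b_j)$, and $\norm{\kappa_p(\cdot\,;a,b)}_1=|b|^p/p!$. Call $\kappa_p(\cdot\,;a,b)$ a \emph{spike} if $b>0$. For (i) it suffices to write each integrable lower semicontinuous $g\ge0$ as an a.e.\ sum of countably many spikes. The condition $\sum b_j^p<\infty$ is then automatic.

Consider first $c\chi_\Delta$, where $c>0$ and $\Delta$ is a bounded interval. Cut $\Delta$ into intervals of equal length $b$, so small that $\gamma:=b^{p-1}/(p-1)!\le c$. On each of them place $\lfloor c/\gamma\rfloor\geq c/(2\gamma)$ copies of the spike of width $b$. This spike has height $\gamma$ and integral $\gamma b/p$. The resulting sum is at most $c\chi_\Delta$ and has integral at least $c|\Delta|/(2p)$.

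For general $g$, let $g_n=\sum_\Delta(\inf_\Delta g)\chi_\Delta$, where $\Delta$ runs over the half-open dyadic intervals of length $2^{-n}$ in $[-n,n)$. Lower semicontinuity gives $g_n\uparrow g$, so $\int g_n\ge\frac12\int g$ for some $n$. Hence there is a finite sum $h$ of spikes with
\[
h\le g\qquad\text{and}\qquad\int h\ge\frac1{4p}\int g.
\]
Redefine $g-h$ to be $0$ at the finitely many discontinuities of $h$. The result is again nonnegative and lower semicontinuous, so the construction can be repeated. After $N$ rounds the remainder has integral at most $(1-\frac1{4p})^N\int g$. This proves (i).

For (ii), write $\eta=\sum_nh_n$ with real $h_n\in C_c(\R)$ and $\sum\norm{h_n}_1<\infty$. Then $\eta=g_+-g_-$ a.e., where the functions $g_\pm=\sum_n(h_n)_\pm$ are integrable and lower semicontinuous. Expand $g_+(t)$ and $g_-(-t)$ in spikes, and use that $\kappa_p(t;-a,-b)=-\kappa_p(-t;a,b)$ for odd $p$.
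\end{proof}

\section{Form perturbations}\label{s:form}

We apply Theorem \ref{main} to the bounded pair $(H_0^{-1},K)$ and make a projective change of variables.

\begin{proof}[Proof of Theorem \ref{form}]
Let $S=H_0^{-1}$ and $\Omega'=\Omega_{S,K}$. In coordinates $(u,v)$, this measure is carried by $[0,1/c]\times[\delta-1,\norm K]$. Put $A=A(z)=I-zS$.

\emph{Step 1: resolvent moments.}
For the pair $(S,K)$, both sides of \eqref{moments} are entire in $x$. Take $x=i\xi$, multiply by $\xi^ke^{-y\xi}$ with $y>0$, and integrate over $\xi>0$. For $k\ge p$ this gives
\[
\tau\big[((S+y)^{-1}K)^k(S+y)^{-1}\big]=k(k-1)\int\frac{v^{k-2}}{(u+y)^{k+1}}\,d\Omega'.
\]
Integrate from $y$ to $\infty$ and set $z=-1/y$:
\begin{equation}\label{res}
\tau\big[(A^{-1}K)^k\big]=k(k-1)\int\frac{v^{k-2}}{(1-zu)^k}\,d\Omega'.
\end{equation}
By analytic continuation, \eqref{res} holds for all $z\in\C\setminus[0,\infty)$.

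As $z\to-\infty$, we have $A^{-1}\to0$ strongly, since $S$ is injective. So the left-hand side of \eqref{res} tends to $0$ by Lemma \ref{cont}(i). Taking $k$ even, we conclude that $\Omega'(\{u=0\})=0$.

Let $\Omega$ be the image of $u^{-2}\Omega'$ under $(u,v)\mapsto(a,b)=(1/u,v/u)$. Differentiating \eqref{res} in $z$ gives
\begin{equation}\label{res2}
\tau\big[(A^{-1}K)^kA^{-1}S\big]=k(k-1)\int\frac{uv^{k-2}\,d\Omega'}{(1-zu)^{k+1}}=k(k-1)\int\frac{b^{k-2}\,d\Omega}{(a-z)^{k+1}}.
\end{equation}

\emph{Step 2: the weighted identity.}
Define $\eta_p^\pm$ by \eqref{etapm} with this $\Omega$. These functions are lower semicontinuous by Fatou's lemma. They are supported in $[c\delta,\infty)$, because $a\ge c$ and $a+b=a(1+v)\ge c\delta$. By scaling,
\[
\int|\kappa_{p-2}(t;a,\pm ax)|\,t^{-p}\,dt=a^{-2}\phi_\pm(x),\qquad
\phi_\pm(x):=\int|\kappa_{p-2}(t;1,\pm x)|\,t^{-p}\,dt.
\]
Here $x>0$, and $x<1$ for the lower sign. The factor $a^{-2}=u^2$ converts $\Omega$ back to $\Omega'$, so \eqref{weight} gives
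\[
\int\eta_p^\pm(t)\,t^{-p}\,dt=\tau\big[(J^2\phi_\pm)(K_\pm)\big].
\]
Choose $F$ on $(0,\infty)$ with $F^{(p)}(t)=t^{-p}$. By \eqref{taylor}, $\phi_\pm(x)=(\pm1)^pr_{p-2}(F'';1,\pm x)$. Hence
\[
(J^2\phi_\pm)(x)=(\pm1)^pr_p(F;1,\pm x)=\int|\kappa_p(t;1,\pm x)|\,t^{-p}\,dt=\frac{\ell_p^\pm(x)}{(p-1)!},
\]
where the last step uses the substitution $u=|1\pm x-t|/t$. This proves the equality in \eqref{wid}. The inequality follows from $K_-\le(1-\delta)I$.

\emph{Step 3: the trace formula.}
Let $f(\la)=(\la-z)^{-1}$ with $z\notin\R$. For $0\le s\le1$, the operator $A+sK$ is invertible, and $f(H_s)=S^{1/2}(A+sK)^{-1}S^{1/2}$. The Taylor remainder of order $p$ at the parameter value $s$ is therefore
\[
R(s)=(-s)^pS^{1/2}(A^{-1}K)^p(A+sK)^{-1}S^{1/2}\in\Lc_1.
\]
For small $s$, expand $(A+sK)^{-1}$ in a Neumann series. Using \eqref{res2} and $f^{(k)}(a)=(-1)^kk!\,(a-z)^{-k-1}$, we get
\begin{equation}\label{small}
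\tau[R(s)]=s^2\int r_{p-2}(f'';a,sb)\,d\Omega.
\end{equation}
The left-hand side is real analytic in $s\in[0,1]$. By Taylor's formula, the right-hand side equals
\[
\frac{(-s)^p\,p!}{(p-3)!}\int\int_0^1\frac{(1-r)^{p-3}\,uv^{p-2}}{(1+rsv-zu)^{p+1}}\,dr\,d\Omega'(u,v).
\]
This is also real analytic on $[0,1]$, since $|1+rsv-zu|\ge\delta|\im z|/|z|$ and $\int|v|^{p-2}d\Omega'<\infty$. So \eqref{small} holds at $s=1$.

By \eqref{taylor} and \eqref{wid}, Fubini's theorem now gives $\tau[R_p(f)]=\int f^{(p)}\eta_p$. Differentiation in $z$, justified by the formula for $R(1)$ and by \eqref{wid}, extends this to $f(\la)=(\la-z)^{-j}$ for all $j\geq1$. These functions and the constants span $\mathfrak R_b$.
\end{proof}

\end{document}
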